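\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\smCh}{\mathrm{sm}_*\mathrm{Ch}}
\newcommand{\flCh}{\mathrm{fl}_*\mathrm{Ch}}
\newcommand{\smD}{\mathrm{sm}_*\mathrm{D}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
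\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\half}{[\tfrac12]}
\newcommand{\wt}{\widetilde}
\newcommand{\ra}{\rightarrow}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\xra}{\xrightarrow}

\begin{document}

\title[Smooth pushforwards of Chern classes]{Smooth pushforwards of Chern classes generate the Chow ring away from $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow groups of a smooth projective variety in characteristic $0$ are generated, after inverting $2$, by pushforwards of products of divisors along smooth projective morphisms. This answers a question of Koll\'ar and Voisin at every odd prime, for cycles of all dimensions. With integral coefficients, we reduce their question to an explicit series of quadric bundles.
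\end{abstract}

\maketitle

\section{Introduction}

The base field $k$ has characteristic $0$. Varieties are equidimensional but may be disconnected, and subvarieties are closed.

\subsection{Pushforwards of Chern classes}

Let $X$ be a smooth projective variety, and let $\CH^*(X)_{\Ch}$ be the subring of $\CH^*(X)$ generated by the Chern classes of vector bundles. The Riemann--Roch theorem without denominators gives
\begin{equation}
\label{eq: factorial}
    (c-1)!\cdot\CH^c(X)\subseteq\CH^c(X)_{\Ch}
\end{equation}
for $c\geq 1$ (see \cite[Example 15.3.1]{Fulton}). In general Chern classes do not generate the Chow ring, even if $2$ is inverted. For instance, on the flag variety of a simply connected semisimple group, the index of $\CH_0(X)_{\Ch}$ in $\CH_0(X)$ is a multiple of the torsion index of the group \cite[Section 3.2]{KV}, and the torsion index of $E_8$ is divisible by $3$ and by $5$ \cite{Totaro}.

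Koll\'ar and Voisin discovered that the missing classes can be recovered by integrating Chern classes along the fibers of a morphism. They denote by $\CH^*(X)_{\flCh}$, respectively $\CH^*(X)_{\smCh}$, the subgroup generated by the classes $\pi_*z$, where $P$ is smooth, $\pi:P\ra X$ is proper and flat, respectively proper and smooth, and $z\in\CH^*(P)_{\Ch}$.

\begin{thm}[{\cite[Theorem 1.6]{KV}}]
\label{thm: KV flat}
    Every smooth projective variety $X$ satisfies $\CH^*(X)=\CH^*(X)_{\flCh}$.
\end{thm}

From this they deduce that cycles below the middle dimension are combinations of smooth subvarieties, which solves the problem of Borel and Haefliger \cite{BH} in that range. Huang \cite{Huang} has extended both results to algebraic cobordism.

The morphisms constructed in \cite{KV} have singular fibers. Smooth morphisms are much better behaved, because their source remains smooth after base change to any smooth variety. In particular, $\CH^*(-)_{\smCh}$ is a subring which is stable under all pullbacks, as one expects from characteristic classes. Koll\'ar and Voisin ask whether the singular fibers are needed.

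\begin{quest}[{\cite[Question 1.11]{KV}}]
\label{quest: KV}
    Is there a smooth projective variety $X$ with $\CH^*(X)\neq\CH^*(X)_{\smCh}$?
\end{quest}

The question is also recorded in Benoist's survey \cite{Benoist}. By (\ref{eq: factorial}), the two groups agree in codimension at most $2$. Koll\'ar and Voisin prove that they agree for abelian varieties, and they obtain a conditional result for other homogeneous varieties \cite[Theorem 1.12]{KV}. For arbitrary $X$, their method shows only that the quotient is killed by $(c-1)!$ in codimension $c$. Our main result removes all the odd primes from this bound. We write $\nu(c)$ for the $2$-adic valuation of $(c-1)!$.

\begin{thm}[Theorem \ref{thm: main}]
\label{intro: main}
    Let $X$ be a smooth projective variety. Then
    \begin{equation*}
        \CH^*(X)\half=\CH^*(X)_{\smCh}\half.
    \end{equation*}
    More precisely, if $c\geq 1$ and $z\in\CH^c(X)$, then $2^{\nu(c)}z$ is an integral combination of classes $\pi_*(D_1\cdots D_r)$, where $\pi:P\ra X$ is smooth and projective and the $D_i$ are divisor classes on $P$.
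\end{thm}

We do not settle Question \ref{quest: KV} at the prime $2$. We do show that it suffices to test it on the following varieties. For $b\geq e\geq 2$, let $\cE$ be the universal quotient bundle on the Grassmannian $\Gr(e,b)$ of rank $e$ quotients of $k^b$, and let $\cL=\cO_{\bbP^b}(1)$. On $\Gr(e,b)\times\bbP^b$, the bundle $\cE\oplus(\cE^\vee\otimes\cL)$ carries the $\cL$-valued quadratic form $(x,\varphi)\mapsto\varphi(x)$. Let $Q_{e,b}$ be the bundle of isotropic lines, and let $\Lambda_{e,b}\subset Q_{e,b}$ be the locus of lines contained in $\cE^\vee\otimes\cL$.

\begin{thm}[Theorem \ref{thm: integral}]
\label{intro: integral}
    Let $X$ be a smooth projective variety. The group $\CH^*(X)$ is generated by the classes $\pi_*\sigma^*[\Lambda_{e,b}]$, where $\pi:T\ra X$ is smooth and projective and $\sigma:T\ra Q_{e,b}$ is a morphism. Hence, if a variety as in Question \ref{quest: KV} exists, then one of the $Q_{e,b}$ is such a variety.
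\end{thm}

Theorem \ref{intro: main} has two quick applications. It carries over to algebraic cobordism (Corollary \ref{cor: cobordism}). It also solves Kleiman's strong smoothing problem below the middle dimension up to a power of $2$ (Corollary \ref{cor: strong}).

\subsection{The method of Koll\'ar and Voisin}

A \emph{complete bundle-section} is a subscheme of codimension $c$ which is the zero scheme of a section of a vector bundle of rank $c$. The proof of Theorem~\ref{thm: KV flat} has two parts. The first is geometric.

\begin{thm}[{\cite[Theorem 1.9]{KV}}]
\label{thm: KV cbs}
    Let $Z\subset X$ be smooth projective varieties with $4\dim(Z)<\dim(X)$. There is a sequence of blow-ups of smooth complete bundle-sections after which the strict transform of $Z$ is a connected component of a smooth complete bundle-section.
\end{thm}

The second part shows that $\CH^*(-)_{\flCh}$ is preserved by pushforward along these blow-ups. This is reduced to the case of the inclusion of a smooth hypersurface $Y\subset X$, which is handled by blowing up its graph in $Y\times X$. The resulting variety is flat over $X$, but its fibers over $Y$ are reducible. This is the step that does not apply to $\CH^*(-)_{\smCh}$.

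\subsection{From flat morphisms to smooth morphisms}

We borrow from \cite{KV} the idea of blowing up smaller subvarieties until a cycle becomes a component of a zero scheme, but we use neither Theorem \ref{thm: KV flat} nor Theorem \ref{thm: KV cbs}. Our substitute for the latter has an ambient space which is smooth over $X$.

\begin{thm}[Theorem \ref{thm: component}]
\label{intro: component}
    Let $h:Z\ra X$ be a morphism of smooth projective varieties. There exist a tower of projective bundles $P\ra X\times Z$, a section $f$ of a vector bundle $N$ on $P$, and an open and closed subscheme $W$ of the zero scheme of $f$, such that $W$ is smooth of codimension $\rk(N)$ and maps birationally onto the graph of $h$.
\end{thm}

The difficulty is to iterate. A blow-up is cut out by equations in a tower of projective bundles, and the next center is cut out by equations on the blow-up, but the latter need not extend to the tower. We deal with this by lifting a zero scheme to a projective bundle in which it can be contracted to points and has a very positive conormal bundle (Lemma \ref{lem: contraction}). This plays a role similar to Jouanolou's affine torsor \cite{Jouanolou}, while keeping all varieties projective. The theorem on formal functions then extends the equations (Proposition \ref{prop: transitivity}).

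It remains to separate $W$ from the other zeros of $f$. The contraction provides a divisor which contains these zeros and avoids $W$. From it we obtain a complex $\cO\xra{s}E\xra{g}M$ such that $s$ vanishes exactly on $W$ and $g$ accounts for all the superfluous equations. On the bundle of line quotients $M\ra\zeta$, the pair $(s,g)$ becomes a nowhere vanishing isotropic section of $E\oplus(E^\vee\otimes\zeta)$. This is the morphism $\sigma$ of Theorem \ref{intro: integral}. Finally, a multiple of $[\Lambda_{e,b}]$ by a power of $2$ is a smooth pushforward of Chern classes, by the structure of the Chow ring of orthogonal Grassmannians.

This last part of the argument has several precedents. The map $E\ra\zeta$ is a twisted cosection in the sense of Kiem and Li \cite{KL}, and the relation between cosections and isotropic sections of orthogonal bundles is central to the work of Oh and Thomas \cite{OT}. The prime $2$ enters as it does in the Euler class of Edidin and Graham \cite{EG}. On affine varieties, components of complete intersections are encoded by maps to even-dimensional quadrics in the theory of Euler class groups \cite{AF}.

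\subsection{Organization of the article}

In Section \ref{sec: generalities}, we recall the formal properties of smooth pushforwards, introduce systems of equations, and prove that they can be composed after passing to a tower. Section \ref{sec: blow-ups} applies this to blow-ups and proves Theorem \ref{intro: component}. In Section \ref{sec: quadrics}, we construct the morphisms to quadric bundles, and we deduce Theorems \ref{intro: integral} and \ref{intro: main} and their corollaries.

\section{Generalities on smooth pushforwards and systems of equations}
\label{sec: generalities}

\subsection{Notation and smooth pushforwards}

For a vector bundle $E$, we denote by $\bbP(E)$ the bundle of lines in $E$, and by $\cO(-1)\subset E$ its tautological subbundle. Pullbacks of bundles and sections are usually left implicit. The zero scheme of a section $s$ is $Z(s)$, and the ideal sheaf of a subscheme $W$ is $I_W$.

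A \emph{tower} $P'\ra P$ is a composition of projective bundles of vector bundles. A \emph{lift} of a subvariety $W\subset P$ is a subvariety of $P'$ which maps isomorphically onto $W$. We denote it again by $W$.

From now on, we only allow projective morphisms in the definition of $\CH^*(X)_{\smCh}$. This can only make the group smaller. The following facts are \cite[Remark 3.2, Lemma 3.4(i), Remark 3.1]{KV}, whose proofs preserve projectivity.

\begin{prop}
\label{prop: formal}
    Let $\phi:Y\ra X$ be a morphism of smooth projective varieties.
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item If $\phi$ is smooth, then $\phi_*(\CH^*(Y)_{\smCh})\subseteq\CH^*(X)_{\smCh}$.
        \item We have $\phi^*(\CH^*(X)_{\smCh})\subseteq\CH^*(Y)_{\smCh}$.
        \item The group $\CH^*(X)_{\smCh}$ is generated by the classes $\pi_*(D_1\cdots D_r)$, where $\pi:P\ra X$ is smooth and projective and $D_i\in\CH^1(P)$.
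    \end{enumerate}
\end{prop}

\subsection{Systems of equations}

Until the end of this section, $P$ is a smooth projective variety and $W\subset P$ is a smooth subvariety.

\begin{Def}
\label{def: system}
    A \emph{system of equations} for $W$ in $P$, or simply a \emph{system}, is a sequence of morphisms of vector bundles
    \begin{equation*}
        \cO_P\xra{\ s\ }E\xra{\ g\ }M
    \end{equation*}
    with $g\circ s=0$, such that
    \begin{enumerate}[label=(S\arabic*)]
        \item $W$ is an open subscheme of $Z(s)$,
        \item $g$ is surjective at every point of $W$,
        \item $\rk(E)-\rk(M)=\codim(W,P)$.
    \end{enumerate}
    We call $E$ and $M$ the \emph{bundles} of the system. The system is \emph{tight} if $Z(s)=W$, and \emph{free} if $M=0$.
\end{Def}

In a neighborhood of $W$, the kernel of $g$ is a vector bundle of rank $\codim(W,P)$, and $s$ is a section of it with zero scheme $W$. This section is therefore regular, and its differential identifies the normal bundle of $W$ with $\ker(g)|_W$.

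We will need tight systems to blow up and to compute cycle classes, and free systems to extend sections. The next notion allows us to pass from one kind to the other.

\begin{Def}
\label{def: isolate}
    A line bundle $L$ on $P$ \emph{isolates} $W$ if there are a morphism $\psi:P\ra\bar P$ to a projective scheme, an ample line bundle $\bar L$ on $\bar P$ with $\psi^*\bar L\cong L$, and a finite set $\Sigma$ of closed points of $\bar P$, such that $W=\psi^{-1}(\Sigma)$ as sets.
\end{Def}

\begin{lem}
\label{lem: v}
    Assume that $L$ isolates $W$, and let $\cG$ be a coherent sheaf on $P$ whose support is disjoint from $W$. Then there are $a>0$ and $v\in H^0(P,L^a)$ such that $v$ annihilates $\cG$ and vanishes nowhere on $W$.
\end{lem}

\begin{proof}
    The image $R$ of the support of $\cG$ in $\bar P$ is closed and disjoint from $\Sigma$. By Serre vanishing for the ideal of $R\cup\Sigma$, some power of $\bar L$ has a section which vanishes on $R$ and at no point of $\Sigma$. A large power of its pullback annihilates $\cG$.
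\end{proof}

\begin{lem}
\label{lem: tight}
    Assume that $W$ has a system with bundles $E$ and $M$, and that $L$ isolates $W$. Let $\cH$ be an ample line bundle on $P$. Then, for some integers $a,m,r$, the subvariety $W$ has a tight system with bundles
    \begin{equation*}
        E\oplus(\cH^m)^{\oplus r}\quad\text{and}\quad M\oplus(\cH^m\otimes L^a)^{\oplus r}.
    \end{equation*}
\end{lem}

\begin{proof}
    Let $(s,g)$ be the system. Let $J\subseteq I_W$ and $\mathcal K$ be the image and the kernel of $s^\vee:E^\vee\ra\cO_P$. By (S1), Lemma \ref{lem: v} applies to $I_W/J$. It gives $v\in H^0(P,L^a)$, nowhere zero on $W$, with $vI_W\subseteq J\otimes L^a$.

    Choose $m$ so large that $I_W\otimes\cH^m$ is generated by global sections $u_1,\dots,u_r$ and that $H^1(P,\mathcal K\otimes\cH^m\otimes L^a)=0$. Each section $vu_i$ of $J\otimes\cH^m\otimes L^a$ is then of the form $\beta_i(s)$ for a morphism $\beta_i:E\ra\cH^m\otimes L^a$. With $u=(u_i)$ and $\beta=(\beta_i)$, put
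    \begin{equation*}
        s'=(s,u),\qquad g'(x,y)=(g(x),\,vy-\beta(x)).
    \end{equation*}
    Then $g'\circ s'=0$ and $Z(s')=W$. The map $g'$ is surjective along $W$, because $g$ is surjective and $v$ is invertible there. The difference of the ranks has not changed.
\end{proof}

\subsection{Contraction and extension}

We now show that a subvariety with a system can always be isolated in a projective bundle.

\begin{lem}
\label{lem: contraction}
    Assume that $W$ has a system with bundles $E$ and $M$. Let $\cH$ be an ample line bundle on $P$, and let $m$ be such that $\cH^m$ and $E\otimes\cH^m$ are globally generated. Then there are a projective bundle $P'\ra P$, a lift of $W$ to $P'$, and a line bundle $\xi$ on $P'$ with the following properties.
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item The line bundle $\xi$ is trivial on $W$ and isolates $W$.
        \item For some $r$, the subvariety $W\subset P'$ has a system with bundles $(\cH^{-m}\otimes\xi)^{\oplus r}$ and $M\otimes\xi$.
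    \end{enumerate}
\end{lem}

\begin{proof}
    Let $(s,g)$ be the system. Choose a surjection $\phi:G\ra E$ with $G=(\cH^{-m})^{\oplus r}$. The kernel $K$ of $(\phi,-s):G\oplus\cO_P\ra E$ is a vector bundle of rank $r+1-\rk(E)$. Set $P'=\bbP(K)$ and $\xi=\cO(1)$. The tautological inclusion $\xi^{-1}\ra G\oplus\cO$ consists of two sections
    \begin{equation*}
        t\in H^0(P',G\otimes\xi),\qquad\lambda\in H^0(P',\xi),
    \end{equation*}
    which have no common zero and satisfy $\phi(t)=\lambda s$.

    On $Z(t)$, the section $\lambda$ is invertible, so that $Z(t)$ maps isomorphically onto $Z(s)$. This gives a lift of $W$ which is open in $Z(t)$ and on which $\xi$ is trivial. We have $g\phi(t)=\lambda g(s)=0$, the map $g\phi$ is surjective along $W$, and
    \begin{equation*}
        \codim(W,P')=\codim(W,P)+r-\rk(E)=r-\rk(M).
    \end{equation*}
    So $(t,g\phi)$ is a system, which proves (ii).

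    Since $G^\vee$ is globally generated, the sections $\langle\gamma,t\rangle$ of $\xi$, where $\gamma$ runs through a basis of $H^0(P,G^\vee)$, have common zero scheme $Z(t)$. Together with $\lambda$, they define a morphism from $P'$ to a projective space, and $Z(t)$ is one of its fibers. Let $\psi:P'\ra\bar P$ be the first map in its Stein factorization. Then $\xi$ is the pullback of an ample line bundle on $\bar P$, and the connected components of $Z(t)$ are set-theoretic fibers of $\psi$. As $W$ is a union of such components, $\xi$ isolates $W$.
\end{proof}

\begin{lem}
\label{lem: free}
    If $W$ has a system in $P$, then it has a lift to a tower over $P$ in which it has a free system.
\end{lem}

\begin{proof}
    By Lemma \ref{lem: contraction}, we may assume that $W$ has a system $\cO\xra{s}E\xra{g}M$ and is isolated by a line bundle $L$. Lemma \ref{lem: v}, applied to $\coker(g)$, gives $v\in H^0(P,L^a)$, nowhere zero on $W$, with $vM\subseteq\im(g)\otimes L^a$. Let $\cH$ be ample on $P$. For $m\gg0$, there is a surjection $\gamma:G\ra M$ with $G=(\cH^{-m})^{\oplus r}$, and $H^1(P,\ker(g)\otimes L^a\otimes\cH^m)=0$. Hence there is a morphism $\beta:G\ra E\otimes L^a$ with $g\beta=v\gamma$.

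    The kernel $N$ of the surjection $(g,\gamma):E\oplus G\ra M$ is a vector bundle of rank $\codim(W,P)+r$. On $P'=\bbP(G\oplus\cO_P)$, let $\tau\in H^0(P',G(1))$ and $\lambda\in H^0(P',\cO(1))$ be the tautological sections, and put
    \begin{equation*}
        f=(\lambda vs-\beta(\tau),\ v\tau)\in H^0(P',(E\oplus G)\otimes L^a(1)).
    \end{equation*}
    We have $(g,\gamma)(f)=\lambda v\,g(s)-g\beta(\tau)+v\gamma(\tau)=0$, so $f$ is a section of $N\otimes L^a(1)$. Where $v$ is invertible, $Z(f)$ is defined by $\tau=0$ and $s=0$. Lift $W$ to the section $\{\tau=0\}$ of $P'\ra P$. This lift is open in $Z(f)$, and its codimension is $\rk(N)$.
\end{proof}

The following transitivity property is the main result of this section. Note that only the bundles of the second system are assumed to extend to $P$, and not its morphisms.

\begin{prop}
\label{prop: transitivity}
    Assume that $W$ has a system in $P$. Let $E$ and $M$ be vector bundles on $P$, and let $C\subset W$ be a smooth subvariety with a system
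    \begin{equation*}
        \cO_W\xra{\ s\ }E|_W\xra{\ g\ }M|_W
    \end{equation*}
    in $W$. Then $W$ has a lift to a tower $P'\ra P$ such that $C$ has a system in $P'$.
\end{prop}

\begin{proof}
    By Lemma \ref{lem: free}, we may assume that the system of $W$ is free. Put $A=E\oplus M\oplus(E^\vee\otimes M)$, and let $\cH$ be ample on $P$. Apply Lemma \ref{lem: contraction} with $m$ so large that
    \begin{equation}
    \label{eq: vanishing}
        H^j(W,A\otimes\cH^{lm})=0\quad\text{for all } j\geq1 \text{ and } l\geq1.
    \end{equation}
    We obtain a lift $W\subset P'$, isolated by a line bundle $\xi$, and a free system $t\in H^0(P',N)$, where $N^\vee|_W$ is a direct sum of copies of $\cH^m|_W$. Let $\psi:P'\ra\bar P$, $\bar\xi$ and $\Sigma$ be as in Definition \ref{def: isolate}.

    We have $I_W^l/I_W^{l+1}\cong\Sym^l(N^\vee|_W)$. For $i\geq1$ and $l\geq0$, the sheaf $A\otimes\bigwedge^iN^\vee\otimes I_W^l/I_W^{l+1}$ is thus a direct sum of copies of $(A\otimes\cH^{(i+l)m})|_W$. By (\ref{eq: vanishing}), the restrictions of $A\otimes\bigwedge^iN^\vee$ to all infinitesimal neighborhoods of $W$ have no higher cohomology. As $W=\psi^{-1}(\Sigma)$, the theorem on formal functions \cite[Theorem III.11.1]{Hartshorne} shows that the coherent sheaves
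    \begin{equation*}
        R^j\psi_*\bigl(A\otimes\textstyle\bigwedge^iN^\vee\bigr),\qquad i\geq1,\ j\geq1,
    \end{equation*}
    vanish at the points of $\Sigma$. The union of their supports and of $\psi(Z(t)\setminus W)$ is therefore closed and disjoint from $\Sigma$. Choose a section $\bar v$ of a positive power $\bar\xi^a$ which vanishes on this union and at no point of $\Sigma$. Put $v=\psi^*\bar v$ and $U=\{v\neq0\}$. Then $Z(t)\cap U=W$. Since $\{\bar v\neq0\}$ is affine, we have
    \begin{equation*}
        H^j\bigl(U,A\otimes\textstyle\bigwedge^iN^\vee\bigr)=0\quad\text{for all } i\geq1 \text{ and } j\geq1.
    \end{equation*}
    On $U$, the Koszul complex of $t$ resolves $I_W$ by the bundles $\bigwedge^iN^\vee$ with $i\geq1$. Tensor it with $A$ and break it into short exact sequences. We find that $A\otimes I_W$ and the kernel of $A\otimes N^\vee\ra A\otimes I_W$ have no higher cohomology on $U$. Hence the sequence
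    \begin{equation}
    \label{eq: exact}
        H^0(U,A\otimes N^\vee)\xra{\ t\ }H^0(U,A)\longrightarrow H^0(W,A|_W)\longrightarrow0
    \end{equation}
    is exact, and the same is true for each direct summand of $A$.

    By (\ref{eq: exact}), the morphisms $s$ and $g$ extend to morphisms $\tilde s$ and $\tilde g$ over $U$. The section $\tilde g(\tilde s)$ of $M$ vanishes on $W$. By (\ref{eq: exact}) again, it equals $\beta(t)$ for some $\beta:N|_U\ra M|_U$. We get a complex on $U$:
    \begin{equation*}
        \cO\xra{(t,\tilde s)}N\oplus E\xra{(-\beta,\tilde g)}M.
    \end{equation*}
    The zero scheme of its first map is $Z(s)\subset W$, and its second map is surjective along $C$. Moreover,
    \begin{equation*}
        \rk(N)+\rk(E)-\rk(M)=\codim(W,P')+\codim(C,W)=\codim(C,P').
    \end{equation*}
    By \cite[Lemma II.5.14]{Hartshorne}, for $n\gg0$ the products of these two maps with $v^n$ extend to morphisms
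    \begin{equation*}
        \cO_{P'}\longrightarrow(N\oplus E)\otimes\xi^{an}\longrightarrow M\otimes\xi^{2an}
    \end{equation*}
    whose composition is zero. Conditions (S1) and (S2) can be checked on $U$, so this is a system for $C$ in $P'$.
\end{proof}

\section{Blow-ups and towers of projective bundles}
\label{sec: blow-ups}

\subsection{Presentations}

We fix a smooth projective variety $Y$.

\begin{Def}
    Let $W$ be a smooth projective variety with a morphism to $Y$. A \emph{presentation} of $W$ over $Y$ is a closed embedding $W\hra P$ over $Y$, where $P\ra Y$ is a tower, such that $W$ has a system in $P$. A vector bundle on $W$ is \emph{ambient} for this presentation if it is isomorphic to the restriction of a vector bundle on $P$.
\end{Def}

Ambient bundles are stable under direct sums, tensor products and duals. They include the bundles pulled back from $Y$ and at least one ample line bundle. The variety $Y$ has a trivial presentation, with $P=Y$ and $E=M=0$.

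\begin{prop}
\label{prop: stability}
    Fix a presentation of $W$ over $Y$, and let $W_1\ra W$ be one of the following morphisms:
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item the inclusion of a smooth subvariety which has a system in $W$ with ambient bundles,
        \item the projective bundle of an ambient bundle,
        \item the blow-up of a smooth subvariety $C$ of positive codimension which has a tight system in $W$ with ambient bundles.
    \end{enumerate}
    Then $W_1$ has a presentation over $Y$ for which the pullbacks of all ambient bundles of $W$ are ambient. Moreover, $\cO(1)$ is ambient in case \textup{(ii)}, and the line bundle of the exceptional divisor is ambient in case \textup{(iii)}.
\end{prop}

\begin{proof}
    Let $W\subset P$ be the presentation. Case (i) is Proposition \ref{prop: transitivity}. In case (ii), we have $W_1=\bbP(A|_W)\subset\bbP(A)$ for a vector bundle $A$ on $P$, and the system of $W$ pulls back to a system of $W_1$.

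    In case (iii), let $\cO_W\xra{s}E\xra{g}M$ be the tight system of $C$. Let $T_1=\bbP(E)\ra W$, with tautological subbundle $y:\ell\hra E$. Let $T_2=\bbP(\ell\oplus\cO)\ra T_1$, with $\xi=\cO(1)$ and tautological sections $\lambda\in H^0(T_2,\ell\otimes\xi)$ and $\mu\in H^0(T_2,\xi)$. On $T_2$, consider
    \begin{equation*}
        \cO\xra{\ s'\ }(E\otimes\xi)\oplus(M\otimes\ell^{-1})\xra{\ g'\ }M\otimes\xi,
    \end{equation*}
    where
    \begin{equation*}
        s'=(\mu s-y(\lambda),\ g\circ y),\qquad g'(x_1,x_2)=g(x_1)+\lambda x_2.
    \end{equation*}
    We have $g'\circ s'=\mu g(s)=0$. We claim that $Z(s')$ is the blow-up $W_1$ and that $(s',g')$ is a system for it.

    Where $\mu=0$, the section $y(\lambda)$ does not vanish. So $Z(s')$ lies in the open set $\{\mu\neq0\}$, which is the total space of $\ell$. Setting $\mu=1$, its equations are
    \begin{equation*}
        s=y(\lambda),\qquad g\circ y=0.
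    \end{equation*}
    Over $W\setminus C$, the section $s$ does not vanish, by tightness. The first equation then determines $\ell$ and $\lambda$, forces $\lambda$ to be invertible, and implies the second one. Thus $Z(s')\ra W$ is an isomorphism over $W\setminus C$.

    Over the neighborhood of $C$ where $g$ is surjective, $N=\ker(g)$ is a vector bundle, and the second equation defines $\bbP(N)\subset T_1$. The first equation determines $\lambda$, and it identifies $Z(s')$ with the zero scheme of the image of $s$ in $N/\ell$ on $\bbP(N)$. As $s$ is a regular section of $N$ with zero scheme $C$, this is the blow-up of $C$, and the line bundle of its exceptional divisor is $\ell$. Hence $Z(s')\cong W_1$, with exceptional divisor $\{\lambda=0\}$.

    The map $g'$ is surjective at the points of $Z(s')$ over $C$ because $g$ is, and at the other points because $\lambda$ is invertible. The difference of the ranks is $\rk(E)=\dim(T_2)-\dim(W)$. This proves the claim. We conclude by applying (ii) to $T_1\ra W$ and to $T_2\ra T_1$, and then (i) to $W_1\subset T_2$.
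\end{proof}

\subsection{Cycles as components of zero schemes}

The next result is proved by blowing up a flag of very ample sections of a subvariety, starting from the smallest member. At each stage, the earlier blow-ups make the next member contractible and provide it with equations.

\begin{prop}
\label{prop: flag}
    Let $\Gamma\subset Y$ be a smooth subvariety whose normal bundle is the restriction of a vector bundle on $Y$. Then there is a birational morphism $\wt\Gamma\ra\Gamma$ such that $\wt\Gamma$ is smooth, projective, and has a presentation over $Y$.
\end{prop}

\begin{proof}
    If $\Gamma$ has codimension $0$, it has the system with $E=M=0$. We assume that the codimension is positive, and we put $d=\dim(\Gamma)$.

    \smallskip
    \emph{Step 1: the flag.} By descending induction, we construct smooth subvarieties
    \begin{equation*}
        \Gamma=\Gamma_d\supset\Gamma_{d-1}\supset\dots\supset\Gamma_0\supset\Gamma_{-1}=\emptyset,\qquad\dim(\Gamma_i)=i,
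    \end{equation*}
    and vector bundles $N_i$ on $Y$ with isomorphisms $N_i|_{\Gamma_i}\cong N_{\Gamma_i/Y}$. The bundle $N_d$ is given. Suppose that $\Gamma_i$ and $N_i$ are constructed for some $i\geq0$. Choose a very ample line bundle $\cH_i$ on $Y$ such that $I_{\Gamma_i}\otimes\cH_i$ is globally generated and
    \begin{equation}
    \label{eq: H1}
        H^1(Y,N_i\otimes\cH_i\otimes I_{\Gamma_i}^2)=0.
    \end{equation}
    By Bertini's theorem, there is a section $h_i\in H^0(Y,\cH_i)$ whose zero scheme is transverse to $\Gamma_i$. We put $\Gamma_{i-1}=\Gamma_i\cap Z(h_i)$ and $N_{i-1}=N_i\oplus\cH_i$.

    As $I_{\Gamma_i}/I_{\Gamma_i}^2\cong N_i^\vee|_{\Gamma_i}$, we can view $h_i\cdot\mathrm{id}$ as a section of $N_i\otimes\cH_i\otimes I_{\Gamma_i}/I_{\Gamma_i}^2$. By (\ref{eq: H1}), it lifts to a section $f_i$ of $N_i\otimes\cH_i\otimes I_{\Gamma_i}$. Near a point of $\Gamma_i$, choose generators $y_\alpha$ of $I_{\Gamma_i}$ which give a basis of $I_{\Gamma_i}/I_{\Gamma_i}^2$, lift the dual basis to a frame of $N_i$, and trivialize $\cH_i$. The components of $f_i$ then take the form
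    \begin{equation}
    \label{eq: local f}
        f_{i,\alpha}=h_iy_\alpha+\sum_{\beta,\gamma}a_{\alpha\beta\gamma}\,y_\beta y_\gamma
    \end{equation}
    for some regular functions $a_{\alpha\beta\gamma}$.

    \smallskip
    \emph{Step 2: the blow-ups.} Put $Y_0=Y$ and $D_0=0$. For $0\leq i\leq j\leq d$, we denote by $\Gamma_{j,i}\subset Y_i$ the strict transform of $\Gamma_j$, and we put $C_i=\Gamma_{i,i}$. Here $Y_{i+1}\ra Y_i$ is defined for $i<d$ as the blow-up of $C_i$, and $D_{i+1}$ is the sum of its exceptional divisor and of the pullback of $D_i$.

    Suppose that one blows up a smooth center contained in a smooth subvariety $S$ of larger dimension. Then the strict transform of $S$ is smooth, and the ideal of $S$ pulls back to the product of the ideals of this strict transform and of the exceptional divisor. By induction on $i$, all the $Y_i$ and $\Gamma_{j,i}$ are smooth, and
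    \begin{equation}
    \label{eq: ideals}
        I_{\Gamma_j}\cdot\cO_{Y_i}=I_{\Gamma_{j,i}}\cdot\cO_{Y_i}(-D_i)\ \text{ for } j\geq i,\qquad I_{\Gamma_{i-1}}\cdot\cO_{Y_i}=\cO_{Y_i}(-D_i).
    \end{equation}

    \smallskip
    \emph{Step 3: equations for $C_i$.} We claim that, for $0\leq i\leq d$, the subvariety $C_i\subset Y_i$ is isolated by $\cH_i(-D_i)$ and has a free system with bundle $N_i\otimes\cH_i(-2D_i)$.

    Let $\delta$ be the canonical section of $\cO(D_i)$. By (\ref{eq: ideals}), the quotients $u/\delta$, for $u\in H^0(Y,I_{\Gamma_i}\otimes\cH_i)$, are sections of $\cH_i(-D_i)$ with common zero scheme $C_i$. The ideal $I_{\Gamma_{i-1}}$ is generated by $I_{\Gamma_i}$ and $h_i$. So the second equality in (\ref{eq: ideals}) shows that $\eta=h_i/\delta$ is a section of $\cH_i(-D_i)$ which vanishes nowhere on $C_i$. These sections define a morphism from $Y_i$ to a projective space, and $C_i$ is one of its fibers. This proves the first assertion.

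    Now write $y_\alpha=\delta y'_\alpha$ locally on $Y_i$. By (\ref{eq: ideals}), the $y'_\alpha$ generate $I_{C_i}$, and (\ref{eq: local f}) becomes
    \begin{equation*}
        f_{i,\alpha}/\delta^2=\eta\,y'_\alpha+\sum_{\beta,\gamma}a_{\alpha\beta\gamma}\,y'_\beta y'_\gamma.
    \end{equation*}
    Since $D_i$ lies over $\Gamma_i$, this shows that $f_i/\delta^2$ is a global section of $N_i\otimes\cH_i(-2D_i)$. As $\eta$ is invertible along $C_i$, Nakayama's lemma shows that its components generate $I_{C_i}$ in a neighborhood of $C_i$. Finally, $\rk(N_i)=\codim(C_i,Y_i)$. This proves the claim.

    \smallskip
    \emph{Step 4: conclusion.} We show by induction on $i$ that $Y_i$ has a presentation over $Y$ for which $\cO(D_i)$ is ambient. This is trivial for $i=0$. Assume it for some $i\leq d$. By Step 3, and by Lemma \ref{lem: tight} applied with an ambient ample line bundle, $C_i$ has a tight system in $Y_i$ with ambient bundles. If $i<d$, Proposition~\ref{prop: stability}(iii) gives the statement for $i+1$. If $i=d$, Proposition \ref{prop: stability}(i) gives a presentation of $\wt\Gamma=C_d$, which is the strict transform of $\Gamma$.
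\end{proof}

The hypothesis on the normal bundle is automatically satisfied by graphs.

\begin{thm}
\label{thm: component}
    Let $h:Z\ra X$ be a morphism of smooth projective varieties. There exist a tower $P\ra X\times Z$ and a smooth subvariety $W\subset P$ which has a free system and maps birationally onto the graph of $h$. The same statement holds with ``tight'' in place of ``free''.
\end{thm}

\begin{proof}
    The normal bundle of the graph in $Y=X\times Z$ is the restriction of the pullback of the tangent bundle of $X$. So Proposition \ref{prop: flag} gives $P$ and $W$ with some system. After lifting $W$ to a further tower, we obtain a free system by Lemma \ref{lem: free}, or a tight system by Lemmas \ref{lem: contraction} and \ref{lem: tight}.
\end{proof}

\section{Quadric bundles and generation of the Chow ring}
\label{sec: quadrics}

\subsection{The quadric bundles \texorpdfstring{$Q_{e,b}$}{Q(e,b)}}

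Fix $b\geq e\geq2$. With the notation of the introduction, put
\begin{equation*}
    B=\Gr(e,b)\times\bbP^b,\qquad\cF=\cE^\vee\otimes\cL,\qquad\cV=\cE\oplus\cF.
\end{equation*}
The quadric bundle $Q=Q_{e,b}\subset\bbP(\cV)$ is smooth over $B$, and $\Lambda=\Lambda_{e,b}=\bbP(\cF)$ has codimension $e-1$ in $Q$. Let $\ell\subset\cV$ be the tautological line bundle on $Q$. Then $\Lambda$ is the zero scheme of the projection $\ell\ra\cE$, and
\begin{equation}
\label{eq: normal}
    N_{\Lambda/Q}=\ker\bigl(\ell^{-1}\otimes\cE\longrightarrow\ell^{-2}\otimes\cL\bigr),
\end{equation}
where the map is given by the pairing of $\cE$ with $\ell\subset\cF$.

The next proposition is the only place where $2$ is inverted. It is a variant of the computations of Edidin and Graham \cite{EG}.

\begin{prop}
\label{prop: quadric}
    There is an integer $a\geq0$ such that $2^a[\Lambda]\in\CH^*(Q)_{\smCh}$.
\end{prop}

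\begin{proof}
    The subbundle $\cF\subset\cV$ defines a section $B'$ of the bundle of maximal isotropic subspaces of $\cV$. Let $q:S\ra B$ be the connected component of this bundle which contains $B'$, and let $\cW$ be the tautological bundle of rank $e$ on $S$. Over an open subset of $B$ on which $\cE$ and $\cL$ are trivial, $S$ is a product with fiber the split spinor variety $S_0$, and $\cW$ is the pullback of the tautological bundle $\cW_0$ on $S_0$.

    The variety $S_0$ has a cellular decomposition. Its Chow ring is generated by the special Schubert classes $\tau_1,\dots,\tau_{e-1}$, which satisfy $2\tau_i=c_i(\cW_0^\vee)$ (see \cite[\S\S85--86]{EKM}). We deduce that, for every closed subset $R\subseteq B$, the group $\CH_*(q^{-1}(R))\half$ is generated by classes $w\cap q^*\alpha$, where $w$ is a monomial in the Chern classes of $\cW$ and $\alpha\in\CH_*(R)\half$. Indeed, this holds over a dense open subset of $R$ by \cite[Example 1.10.2]{Fulton}, and the statement follows from the localization sequence by Noetherian induction. Take $R=B$. As $\CH^*(B)$ is generated by Chern classes, we get $2^a[B']\in\CH^*(S)_{\Ch}$ for some $a$.

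    Consider the two natural morphisms
    \begin{equation*}
        S\xleftarrow{\ \varpi\ }\bbP(\cW)\xra{\ \rho\ }Q.
    \end{equation*}
    Locally over $B$, the morphism $\rho$ is the base change of an $\mathrm{SO}(2e)$-equivariant morphism from $\bbP(\cW_0)$ to a quadric, on which this group acts transitively. Hence $\rho$ is smooth. It maps $\varpi^{-1}(B')=\bbP(\cF)$ isomorphically onto $\Lambda$. Therefore $2^a[\Lambda]=\rho_*\varpi^*(2^a[B'])$ belongs to $\CH^*(Q)_{\smCh}$.
\end{proof}

\begin{prop}
\label{prop: cosection}
    Let $W\subset P$ be smooth projective varieties, and assume that $W$ has a tight system in $P$. Then there are a projective bundle $p:T\ra P$, integers $b\geq e\geq2$, and a morphism $\sigma:T\ra Q_{e,b}$ such that
    \begin{equation*}
        p_*\sigma^*[\Lambda_{e,b}]=\pm[W]\quad\text{in }\CH^*(P).
    \end{equation*}
\end{prop}

\begin{proof}
    Let $\cO\xra{s}E\xra{g}M$ be the system, and put $e=\rk(E)$ and $r=\rk(M)$. We may assume that $e\geq r\geq2$: add a trivial bundle to both $E$ and $M$, and extend $g$ by the identity and $s$ by zero.

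    Let $T=\bbP(M^\vee)$ and $\zeta=\cO(1)$. On $T$, there is a tautological exact sequence
    \begin{equation}
    \label{eq: tautological}
        0\longrightarrow M_1\longrightarrow M\longrightarrow\zeta\longrightarrow0.
    \end{equation}
    Let $g_1:E\ra\zeta$ be the composition of $g$ with $M\ra\zeta$, and put $W_T=p^{-1}(W)$. The section $(s,g_1)$ of $E\oplus(E^\vee\otimes\zeta)$ vanishes nowhere. Indeed, $s$ does not vanish outside $W_T$, and $g_1$ does not vanish on $W_T$ by (S2). This section is isotropic, because $g_1(s)=0$.

    Choose a line bundle $\cH$ on $T$ such that $E\otimes\cH$ and $\zeta\otimes\cH^2$ are globally generated. For $b$ large, there is a morphism $T\ra B$ under which $\cE$ and $\cL$ pull back to these two bundles. Then $\cV$ pulls back to $(E\oplus(E^\vee\otimes\zeta))\otimes\cH$, and $(s,g_1)$ embeds $\cH$ into it as an isotropic subbundle. This defines $\sigma:T\ra Q$, with $\sigma^*\ell=\cH$.

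    We have $\sigma^{-1}(\Lambda)=Z(s)=W_T$ as schemes. By (\ref{eq: normal}), the pullback of $N_{\Lambda/Q}$ to $W_T$ is $\ker(g_1)|_{W_T}$. The normal bundle of $W_T$ in $T$ embeds into it by the differential of $s$, with image $\ker(g)|_{W_T}$. The quotient is $M_1|_{W_T}$, which has rank $r-1$. The excess intersection formula \cite[Theorem 6.3]{Fulton} gives
    \begin{equation*}
        \sigma^*[\Lambda]=c_{r-1}(M_1)\cdot[W_T]=c_{r-1}(M_1)\cdot p^*[W].
    \end{equation*}
    By (\ref{eq: tautological}), we have $c(M_1)=p^*c(M)\cdot(1+c_1(\zeta))^{-1}$. As $p$ has relative dimension $r-1$, it follows that $p_*c_{r-1}(M_1)=(-1)^{r-1}$. The projection formula yields $p_*\sigma^*[\Lambda]=(-1)^{r-1}[W]$.
\end{proof}

\subsection{Generating the Chow ring}

We can now prove the two main theorems of the introduction.

\begin{thm}
\label{thm: integral}
    Let $X$ be a smooth projective variety. The class of every integral subvariety of $X$ is of the form $\pm\pi_*\sigma^*[\Lambda_{e,b}]$, where $\pi:T\ra X$ is smooth and projective and $\sigma:T\ra Q_{e,b}$ is a morphism.

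    Consequently, $\CH^*(X)=\CH^*(X)_{\smCh}$ holds for all smooth projective varieties $X$ over $k$ if and only if $[\Lambda_{e,b}]\in\CH^*(Q_{e,b})_{\smCh}$ for all $b\geq e\geq2$.
\end{thm}

\begin{proof}
    By resolution of singularities \cite{Hironaka}, the class in question is $h_*[Z]$ for a morphism $h:Z\ra X$ with $Z$ smooth and projective. Let $W\subset P$ be given by Theorem \ref{thm: component}, with a tight system. The composition $\pi_0:P\ra X\times Z\ra X$ is smooth and projective. Since $W$ maps birationally onto the graph of $h$, we have $\pi_{0*}[W]=h_*[Z]$. We apply Proposition \ref{prop: cosection} and put $\pi=\pi_0\circ p$. The second assertion follows from the first by Proposition \ref{prop: formal}(i) and (ii).
\end{proof}

Proposition \ref{prop: formal}(i) and (ii) also hold if all smooth proper morphisms are allowed in the definition of $\CH^*(-)_{\smCh}$, as in \cite{KV}. So the equivalence is valid for that definition too.

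\begin{thm}
\label{thm: main}
    Let $X$ be a smooth projective variety, and let $c\geq1$. Then
    \begin{equation*}
        2^{\nu(c)}\cdot\CH^c(X)\subseteq\CH^c(X)_{\smCh}.
    \end{equation*}
    In particular, $\CH^*(X)\half=\CH^*(X)_{\smCh}\half$.
\end{thm}

\begin{proof}
    By Propositions \ref{prop: quadric} and \ref{prop: formal}, each generator given by Theorem \ref{thm: integral} has a multiple by a power of $2$ in $\CH^*(X)_{\smCh}$. So $\CH^c(X)/\CH^c(X)_{\smCh}$ is a $2$-primary torsion group. It is killed by $(c-1)!$ according to (\ref{eq: factorial}), and hence by $2^{\nu(c)}$. In codimension $0$ there is nothing to prove.
\end{proof}

Together with Proposition \ref{prop: formal}(iii), this proves Theorem \ref{intro: main}.

\subsection{Algebraic cobordism and strong smoothing}

Let $\Omega^*$ be the algebraic cobordism of Levine and Morel \cite{LM}. Following Huang \cite[Definition 3.1]{Huang}, let $\Omega^*(X)_{\smD}$ be the subgroup generated by the classes $\pi_*(c_1(L_1)\cdots c_1(L_r))$, where $\pi:P\ra X$ is smooth and projective and the $L_i$ are line bundles on $P$. Huang proves that the analogous classes for flat morphisms generate $\Omega^*(X)$ \cite[Theorem 4.1]{Huang}. His induction on the dimension, combined with Theorem \ref{thm: main}, gives a version for smooth morphisms.

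\begin{cor}
\label{cor: cobordism}
    Let $X$ be a smooth projective variety. Then $\Omega^*(X)\half=\Omega^*(X)_{\smD}\half$.
\end{cor}

\begin{proof}
    Let $\bbL$ be the Lazard ring. The natural map $\theta:\Omega_*(X)\ra\CH_*(X)$ is surjective with kernel $\bbL_{>0}\cdot\Omega_*(X)$ \cite[Theorem 1.2.19]{LM}, and $\Omega_*(X)_{\smD}$ is an $\bbL$-submodule of $\Omega_*(X)$ \cite[Proposition 3.2]{Huang}. By Proposition \ref{prop: formal}(iii), the image of this submodule under $\theta$ is $\CH_*(X)_{\smCh}$. So Theorem \ref{thm: main} gives
    \begin{equation*}
        \Omega_d(X)\half=\Omega_d(X)_{\smD}\half+\sum_{i>0}\bbL_i\cdot\Omega_{d-i}(X)\half.
    \end{equation*}
    Since $\Omega_d(X)=0$ for $d<0$, the result follows by induction on $d$.
\end{proof}

Kleiman's strong smoothing problem asks for smooth representatives of a cycle which are transverse to finitely many given smooth subvarieties. He solves it with rational coefficients when $2d\leq n+1$ \cite{Kleiman}. Koll\'ar and Voisin point out that their flat pushforwards do not solve it integrally for $2d<n$, except on abelian varieties \cite[Introduction]{KV}. Smooth pushforwards do give the required transversality.

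\begin{cor}
\label{cor: strong}
    Let $X$ be a smooth projective variety of dimension $n$, let $V_1,\dots,V_l\subset X$ be smooth subvarieties, and let $z\in\CH_d(X)$ with $2d<n$. Then $2^{\nu(n-d)}z$ is an integral combination of classes of smooth subvarieties of $X$ which are transverse to all the $V_j$.
\end{cor}

\begin{proof}
    By Theorem \ref{intro: main}, it suffices to treat a class $\pi_*(D_1\cdots D_r)$, where $\pi:P\ra X$ is smooth and projective. Every divisor class is a difference of very ample ones, so we may assume that the $D_i$ are very ample. The subvarieties $\pi^{-1}(V_j)$ are smooth. By Bertini's theorem, the intersection $Z$ of general members of the linear systems $|D_i|$ is smooth of dimension $d$ and transverse to all of them. As $\pi$ is smooth, $\pi|_Z$ is transverse to each $V_j$. Since $2d<n$, the morphism $\pi|_Z$ is a closed embedding by \cite[Proposition 2.1 and Remark 2.2]{KV}. Hence $\pi(Z)$ is the required subvariety.
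\end{proof}

\end{document}
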